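\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Fact}[Theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cE}{\mathcal E}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\hcyl}{{h\text{-}\mathit{cyl}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.}}

\title{Instantons and sharp bounds for the Yamabe invariants\\ of cylindrical $4$-manifolds and orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Akutagawa--Botvinnik estimate for cylindrical Yamabe invariants from line bundles to bundles of any rank, and apply it to instantons of fractional charge. For an oriented cylindrical $4$-manifold with slice $Z$ and arbitrary slice metric, we obtain the bound $Y(S^4)/\sqrt{m(Z)}$, where $m(Z)$ is the largest order of a finite subgroup of $\pi_1(Z)$. We compute the orbifold Yamabe invariant of every weighted projective plane with isolated singularities. We also prove that $Y(S^1\times Z)=Y(S^4)/\sqrt{m(Z)}$ whenever the closed oriented $3$-manifold $Z$ admits positive scalar curvature and $\pi_1(Z)$ has torsion.
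\end{abstract}

\section{Introduction}

All manifolds and orbifolds below are oriented, and orbifold singularities are isolated. For a Riemannian $4$-manifold or orbifold $(N,g)$, put
$$
\cE_g(u)=\int_N(6|du|^2+R_gu^2),\qquad
Y(N,[g])=\inf_{0\ne u\in C_c^\infty(N)}\frac{\cE_g(u)}{\|u\|_4^2}.
$$
For compact $N$, write $I(g)=\Vol_g(N)^{-1/2}\int R_g$. The supremum of $Y(N,[g])$ over all metrics is the Yamabe invariant, denoted by $Y(N)$ or $Y^{\orb}(N)$. We set $Y_0=Y(S^4)=8\sqrt6\,\pi$.

Let $X=W\cup_Z(Z\times[0,\infty))$ with $W$ compact. A metric $\bar g$ on $X$ is \emph{cylindrical with slice metric $h$} if it equals $h+dt^2$ for large $t$. The supremum of $Y(X,[\bar g])$ over these metrics is $Y^{\hcyl}(X)$. Let $\lambda_h$ be the least eigenvalue of $-6\Delta_h+R_h$. If $\lambda_h\le0$, then $Y^{\hcyl}(X)\le0$.

Akutagawa and Botvinnik \cite{AB} showed that $Y^{\orb}(M)$ is the cylindrical invariant of the regular part of $M$, taken with round slices. They deduced that
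\begin{equation}\label{AB1}
Y^{\orb}(M)\le Y_0/\sqrt{|\Gamma|}
\end{equation}
for each isotropy group $\Gamma$ of $M$. Their main theorem generalizes work of Gursky and LeBrun \cite{GL}. It states that
\begin{equation}\label{AB2}
Y^{\hcyl}(X)\le\min\bigl\{4\pi\sqrt{2a^2},\ Y(Z\times\R,[h+dt^2])\bigr\}
\end{equation}
if $b_2^-(X)=0$ and $a$ is a non-torsion characteristic class, with compactly supported real representative, whose spin$^c$ Dirac operator has positive $L^2$-index. We improve the first term of \eqref{AB2} and bound the second topologically.

\head{1.1. Harmonic spinors of higher rank}
The conventions for the following statement are in Section 2.

\medskip\noindent{\bf Theorem A.} {\sl Let $(X,\bar g)$ be a cylindrical $4$-manifold with $\lambda_h>0$. Let $S\otimes E$ be a twisted spinor bundle whose twisting curvature $F_A$ has compact support. If $S^\pm\otimes E$ has a non-zero $L^2$-harmonic section, then
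$$
Y(X,[\bar g])\le4\gamma\,\|F_A^\pm\|_{L^2},
$$
where $\gamma=\sqrt2$ if $E$ has rank one, and $\gamma=\sqrt3$ in general.}

\medskip
In rank one, letting $\frac{i}{\pi}F_A$ tend to the harmonic representative of $a$ recovers the first term of \eqref{AB2}. In rank two, an instanton of charge $\kappa$ gives the bound $Y_0\sqrt\kappa$. Our main task is to produce instantons with $\kappa<1$ for arbitrary metrics.

\head{1.2. Arbitrary slices}
For a closed $3$-manifold $Z$, let $m(Z)$ be the largest order of a finite subgroup of the fundamental group of a component of $Z$.

\medskip\noindent{\bf Theorem B.} {\sl For every cylindrical $4$-manifold $X$ and every slice metric $h$,}
$$
Y^{\hcyl}(X)\le Y(Z\times\R,[h+dt^2])\le Y_0/\sqrt{m(Z)}.
$$

No assumption on $b_2^-$ or on an index is needed. For round slices this is \eqref{AB1}, and the second inequality is then an equality.

\head{1.3. Weighted projective planes}
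Let $r\le q\le p$ be pairwise coprime positive integers with $p\ge2$. Let $\CP^2_{(r,q,p)}$ be the quotient of $S^5$ by the circle action with these weights.

\medskip\noindent{\bf Theorem C.} {\sl For $M=\CP^2_{(r,q,p)}$,
$$
Y^{\orb}(M)=
\begin{cases}
\dfrac{Y_0}{\sqrt p}\sqrt{1-\dfrac{(q+r-p)^2}{4qr}}&\text{if }p<q+r,\\[3mm]
\dfrac{Y_0}{\sqrt p}&\text{if }p\ge q+r.
\end{cases}
$$
In the first case the invariant is attained by a self-dual Einstein metric. In both cases the regular part $X$ of $M$ satisfies $Y^{\hcyl}(X)\le Y^{\orb}(M)$ for every slice metric $h$, with equality for the round one.}

\medskip
The previous results are due to Viaclovsky \cite{V}. He derived the upper bound $4\pi\sqrt2\,(r+q+p)/\sqrt{rqp}$ by the method of \eqref{AB2}, and suggested that it is not sharp. He also proved the lower bound in the first case of Theorem C, and settled the case $p=q+r$.

For $p<q+r$ our value is strictly smaller than both his upper bound and \eqref{AB1}. For the weights $(3,4,5)$, for example, both give $(Y^{\orb})^2\le384\pi^2/5$, while the true value is $352\pi^2/5$. For the weights $(1,1,\ell)$, Theorem C turns the estimate $Y^{\orb}(M_\ell)\le8\pi\sqrt{6/\ell}$ of \cite[Theorem D]{AB} into an equality for all $\ell\ge2$.

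\head{1.4. Closed manifolds}
The proof of Theorem B also applies to periodic metrics.

\medskip\noindent{\bf Theorem D.} {\sl Let $Z$ be a closed connected $3$-manifold which admits positive scalar curvature. If $\pi_1(Z)$ has torsion, then
$$
Y(S^1\times Z)=Y_0/\sqrt{m(Z)}.
$$
In particular, $Y(S^1\times(S^3/\Gamma))=8\pi\sqrt{6/|\Gamma|}$.}

\medskip
Thus the positive Yamabe invariants of closed $4$-manifolds accumulate at $0$. We do not determine $Y(S^1\times Z)$ when $\pi_1(Z)$ is free and non-trivial. Nor do we improve the numerical bounds of \cite{GL} for connected sums of copies of $\CP^2$.

\head{1.5. Related work}
The proof of Theorem A adapts the Kato inequality argument in \cite{V}. Bundles of higher rank were related to Yamabe constants by Listing \cite{Li}, and Yang--Mills fields by Gursky, Kelleher and Streets \cite{GKS}. The moduli space in Section 5 is an orbifold version of the one-point moduli space on $\CP^2$ studied by Kotschick \cite{Ko}. Invariant instantons on $S^4$ were studied by Furuta \cite{Fu}. To our knowledge, the idea of obtaining lower bounds by smoothing edge-cone Einstein metrics is Akutagawa's \cite{Ak}. Sharp bounds for three-dimensional space forms were obtained recently through Poincar\'e--Einstein fillings \cite{Lo,MWYZ}; we do not use them.

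\head{1.6. The plan of the paper}
Section 2 proves Theorem A, and Section 3 collects tools from gauge theory. Theorems B, C and D are proved in Sections 4, 5 and 6.

\section{Harmonic spinors and Yamabe constants}

\head{2.1. Twisted spinors}
A \emph{twisted spinor bundle} is a graded Hermitian Clifford module with a compatible connection. Locally it is $S\otimes E$, where $S=S^+\oplus S^-$ is the spinor bundle and $E$ carries a unitary connection $A$. We keep this notation even if the two factors exist only locally. We use the norm $|F|^2=\sum_{i<j}\tr(F_{ij}^*F_{ij})$. The Dirac operator $D_A^\pm$ acts on sections of $S^\pm\otimes E$, and there
\begin{equation}\label{Lich}
D_A^2=\nabla^*\nabla+\tfrac14R+F_A^\pm\cdot{}.
\end{equation}
By reversing the orientation if necessary, we work with $S^-$.

An element $\psi\in S^-\otimes E$ lies in $S^-\otimes E'$ for a subspace $E'\subset E$ of dimension $k\le2$. The least such $k$ is the \emph{rank} of $\psi$.

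\begin{Lemma}\label{alg}
We have $|\langle F^-\cdot\psi,\psi\rangle|\le\gamma|F^-||\psi|^2$, with $\gamma=\sqrt2$ if $\psi$ has rank one and $\gamma=\sqrt3$ in general.
\end{Lemma}

\begin{proof}
Write $F^-=\sum_{a=1}^3\omega_a\otimes F_a$ in an orthogonal basis of $\Lambda^-$ with $|\omega_a|^2=2$. The $\omega_a$ act on $S^-$ as twice the quaternion units. Hence the compression of $F^-\cdot$ to $S^-\otimes E'$ is Hermitian and traceless, with Hilbert--Schmidt norm at most $2|F^-|$. Its eigenvalues therefore have modulus at most $2|F^-|\sqrt{(2k-1)/2k}$.
\end{proof}

\head{2.2. The basic inequality}

\begin{Proposition}\label{basic}
Let $(N,g)$ be a compact $4$-orbifold, or a complete $4$-manifold with $R\ge R_0>0$ outside a compact set. Suppose that $F_A$ has compact support and that $D_A^-$ has non-zero $L^2$-kernel. Let a finite group $\Gamma$, possibly trivial, act freely and isometrically on $N$, each element lifting to an automorphism of the twisted spinor bundle with its connection. Then
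$$
Y(N/\Gamma,[g])\le4\gamma\,|\Gamma|^{-1/2}\|F_A^-\|_{L^2(N)}.
$$
\end{Proposition}

\begin{proof}
The kernel is finite-dimensional \cite{GrL}. Let $\Psi=(\psi_1,\dots,\psi_n)$ be an orthonormal basis. Then $\rho=|\Psi|^2$ is $\Gamma$-invariant. With $V=4\gamma|F_A^-|$, formula \eqref{Lich} and Lemma \ref{alg} give
$$
\Delta\rho\ge2|\nabla\Psi|^2+\tfrac12(R-V)\rho .
$$
The Dirac equation gives $|\nabla_{e_1}\Psi|^2\le3\sum_{j\ge2}|\nabla_{e_j}\Psi|^2$ in any orthonormal frame. Hence $|d\rho|^2\le3\rho|\nabla\Psi|^2$, and $u_\epsilon=(\rho+\epsilon)^{1/3}$ satisfies
$$
6\Delta u_\epsilon\ge(R-V)\rho\,(\rho+\epsilon)^{-2/3}.
$$
Multiply by $\eta^2u_\epsilon$, where $\eta$ is an invariant cut-off function. Integrate over $N/\Gamma$ and let $\epsilon\to0$. For $u=\rho^{1/3}$ we obtain $\eta u\in W^{1,2}$ and
\begin{equation}\label{test}
\cE_g(\eta u)\le\|V\|_2\,\|\eta u\|_4^2+6\int|d\eta|^2u^2.
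\end{equation}
In the compact case, take $\eta=1$.

In the complete case, $f=|\Psi|$ lies in $W^{1,2}$ and satisfies $(-\Delta+R_0/4)f\le\phi$ weakly, for some bounded $\phi\ge0$ of compact support. Thus $f\le(-\Delta+R_0/4)^{-1}\phi$, and the right side is integrable. So $u^2=f^{4/3}\le f+f^2$ is integrable. Now let $\eta\to1$ with $\sup|d\eta|\to0$. If $Y(N/\Gamma,[g])>\|V\|_2$, then \eqref{test} forces $u=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
Choose a positive function $\varphi$ on $X$ which, on each end, is a first eigenfunction of $-6\Delta_h+R_h$. The metric $\varphi^2\bar g$ is complete, with uniformly positive scalar curvature at infinity. Multiplication by $\varphi^{-3/2}$ identifies the $L^2$-harmonic spinors of the two metrics, and $\|F_A^\pm\|_2$ is conformally invariant. Apply Proposition \ref{basic}.
\end{proof}

\begin{Lemma}\label{equal}
Let $N$ be compact, and let $E$ have rank two, with holonomy $SO(3)$ on $\mathfrak{su}(E)$. Suppose that $\ker D_A^-\ne0$ and $Y(N,[g])=4\sqrt3\,\|F_A^-\|_2>0$. Then $(\mathfrak{su}(E),A)$ is isomorphic to $\Lambda^-$ with the Levi-Civita connection of some metric in $[g]$.
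\end{Lemma}

\begin{proof}
Apply \eqref{test} to a single harmonic spinor $\psi$, with $\eta=1$. It shows that $u=|\psi|^{2/3}$ is a bounded Yamabe minimizer, so $u$ is smooth and positive. Replace $g$ by $u^2g$ and $\psi$ by $u^{-3/2}\psi$. Then $|\psi|=1$ and
$$
\int(R+4|\nabla\psi|^2)=-4\int\langle F_A^-\cdot\psi,\psi\rangle\le4\sqrt3\,\|F_A^-\|_2\Vol(N)^{1/2}=\int R.
$$
Thus $\psi$ is parallel, and it has rank two by Lemma \ref{alg}. Locally it is a parallel isomorphism $(S^-)^*\to E$. The endomorphism $\psi\psi^*$ of $E$ is parallel, hence scalar. Conjugation by $\psi$ is the required isomorphism.
\end{proof}

\head{2.3. Coverings}
We also need a form of Aubin's lemma (cf.\ \cite{AN}).

\begin{Lemma}\label{cover}
If $\pi:\hat N\to N$ is a Riemannian covering and $Y(N,[g])\ge0$, then $Y(N,[g])\le Y(\hat N,[\pi^*g])$.
\end{Lemma}

\begin{proof}
For $u\in C_c^\infty(\hat N)$ put $v(x)=(\sum_{\pi(y)=x}u(y)^2)^{1/2}$. Then $\cE(v)\le\cE(u)$ and $\|v\|_4\ge\|u\|_4$.
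\end{proof}

\section{Tools from gauge theory}

\head{3.1. Compactness and degree}
We measure the curvature of an $SO(3)$-connection through its local $SU(2)$-lifts. Its \emph{energy} is $\|F_A\|_2^2$, and its \emph{charge} is
$$
\kappa(A)=\frac1{8\pi^2}\int\tr(F_A\wedge F_A)=\frac1{8\pi^2}\int(|F_A^-|^2-|F_A^+|^2).
$$
An \emph{instanton} is a connection with $F_A^+=0$. Note that $4\sqrt3\,(8\pi^2\kappa)^{1/2}=Y_0\sqrt\kappa$.

The following two facts are standard. See \cite[Chapter 4]{DK}, and \cite{FS} for orbifolds.

\begin{Fact}[Uhlenbeck]\label{Uh}
{\bf (1)} Take a sequence of instantons of bounded energy, for a smoothly convergent sequence of orbifold metrics. Modulo gauge, a subsequence converges in $C^\infty_{\rm loc}$ off a finite set. At a point of this set with isotropy of order $k$, energy at least $8\pi^2/k$ concentrates.

{\bf (2)} If $U'\Subset U$, every instanton of sufficiently small energy on $U$ satisfies $\sup_{U'}|F_A|\le C\|F_A\|_{L^2(U)}$.
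\end{Fact}

\begin{Fact}\label{deg}
Let $s_t$, $t\in[0,1]$, be a smooth family of Fredholm sections of index zero of a Hilbert bundle over a separable Hilbert manifold. Suppose that $\mathcal Z=\{(t,x):s_t(x)=0\}$ is compact. Then the mod $2$ degree of $s_t$ is defined and independent of $t$. If it is non-zero, a connected subset of $\mathcal Z$ meets both $t=0$ and $t=1$.
\end{Fact}

The last assertion is the Leray--Schauder continuation principle.

\head{3.2. Flattening along a hypersurface}
Consider a sequence of compact hypersurfaces $\Sigma_i$ without boundary, possibly with corners, in Riemannian $4$-manifolds. Suppose that each is a union of compact connected \emph{blocks} such that:
\begin{enumerate}
\item[(a)] the blocks, with their neighbours and their neighbourhoods of a fixed width, fall into finitely many isometry types, independent of $i$;
\item[(b)] two blocks are disjoint or meet in a $2$-sphere, and no three blocks meet;
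\item[(c)] all but a bounded number of the blocks of $\Sigma_i$ are simply connected.
\end{enumerate}

\begin{Lemma}\label{flat}
Let $A_i$ be $SO(3)$-instantons whose energy in the fixed-width neighbourhood of $\Sigma_i$ tends to $0$. Then $A_i$ can be changed inside this neighbourhood so that it becomes flat near $\Sigma_i$ and its energy in the neighbourhood still tends to $0$.
\end{Lemma}

\begin{proof}
We drop the index $i$. Let $V_\alpha$ be a thin neighbourhood of a block, and let $e_\alpha$ be the energy on a slightly larger one.

Suppose first that the block is simply connected. Cover $V_\alpha$ by a fixed finite family of balls. Take a radial gauge on each ball, and match these gauges by parallel transport along fixed paths to a base point. All the loops involved bound discs of bounded area. By Fact \ref{Uh}(2), the transition functions are within $C\sqrt{e_\alpha}$ of the identity in $C^1$. Patching the gauges gives a flat connection $B_\alpha$ on $V_\alpha$ with
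$$
\delta_\alpha:=\sup|A-B_\alpha|\le C\sqrt{e_\alpha}.
$$
On the other blocks, Fact \ref{Uh}(1) gives flat connections $B_\alpha$ with $\delta_\alpha\to0$. By (c), $\sum\delta_\alpha^2\to0$.

Each overlap $V_\alpha\cap V_\beta$ is simply connected. On it we therefore have $B_\beta=(\exp\xi)^*B_\alpha$, with $|\xi|+|\nabla\xi|\le C(\delta_\alpha+\delta_\beta)$. Cutting off $\xi$ joins $B_\alpha$ to $B_\beta$ by a flat connection. There are no triple overlaps, so we obtain a flat connection $B$ on a smaller neighbourhood of $\Sigma$, still of fixed width. The difference $a=A-B$ tends to $0$ in $L^2\cap L^\infty$.

Replace $A$ by $B+\chi a$, where $\chi$ vanishes near $\Sigma$, equals $1$ near the edge of this neighbourhood, and has bounded gradient. The new curvature is $\chi F_A+d\chi\wedge a+(\chi^2-\chi)a\wedge a$.
\end{proof}

\section{Cylinders and periodic metrics}

\head{4.1. Invariant instantons on $S^4$}
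Let $\Gamma\subset SO(4)$ be a non-trivial finite group acting freely on $S^3$. It acts on $S^4\subset\R^5$, fixing the poles $x_5=\pm1$. Its preimage $\tilde\Gamma\subset\mathrm{Spin}(4)$ acts on the negative spinor bundle $E$ of the round sphere, which has charge $1$.

The fibres of $E$ at the poles are the two half-spin representations. The rotation $x\mapsto axb^{-1}$ of the unit quaternions has a fixed point exactly when $a$ and $b$ are conjugate. Hence
\begin{equation}\label{traces}
\text{each }\tilde\gamma\in\tilde\Gamma\setminus\{\pm1\}\text{ has different traces at the two poles.}
\end{equation}

For a $\Gamma$-invariant metric $g$, let $\mathcal M(g)$ be the space of $\tilde\Gamma$-invariant instantons on $E$, modulo invariant gauge transformations. Put
$$
c(A)=\frac1{8\pi^2}\int_{S^4}x_5\tr(F_A\wedge F_A).
$$

\begin{Proposition}\label{arc}
For every $\delta\in(0,1)$, there is a connected subset of $\mathcal M(g)$ on which $c$ takes both values $\pm(1-\delta)$.
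\end{Proposition}

\begin{proof}
Since $H^2(S^4)=0$, all these instantons are irreducible. By Fact \ref{Uh}(1), a divergent sequence concentrates all its energy at one point. This point is fixed by $\Gamma$, so $c\to\pm1$. The same holds along a compact family of metrics. Thus $c$ is a proper map to $(-1,1)$, also for such a family.

For the round metric, the full moduli space is the open $5$-ball with the linear action of $SO(5)$, and it is cut out transversally \cite{AHS}. The fixed set of $\Gamma$ is the axis. Its points are represented by the dilates of the standard instanton, which are invariant.

Suppose that two invariant instantons differ by a gauge transformation $u$. By irreducibility, $\tilde\gamma u\tilde\gamma^{-1}=\pm u$. A minus sign would make the trace of $\tilde\gamma$ vanish at both poles, contrary to \eqref{traces}. So $u$ is invariant. Hence $\mathcal M(g_{\rm round})$ is the axis, and it is cut out transversally. Dilation moves $x_5$ monotonically, with non-zero derivative away from the poles. Therefore $c$ maps the axis diffeomorphically onto $(-1,1)$.

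It follows that the section $A\mapsto(F_A^+,c(A)-c_0)$ has index zero and odd degree for the round metric and any $c_0\in(-1,1)$. Apply Fact \ref{deg}, first varying the metric and then varying $c_0$.
\end{proof}

\head{4.2. The upper bound}

\begin{Theorem}\label{per}
Let $Z$ be a closed connected $3$-manifold admitting positive scalar curvature. Let $g$ be a metric of positive scalar curvature on $Z\times\R$, invariant under $t\mapsto t+1$. Then $Y(Z\times\R,[g])\le Y_0/\sqrt{m(Z)}$.
\end{Theorem}

\begin{proof}
If $m(Z)=1$, this is Aubin's inequality. So assume $m(Z)\ge2$.

\emph{Step 1: the universal cover.} By Perelman's work, $Z$ is a connected sum of spherical space forms and copies of $S^1\times S^2$. By Kurosh's theorem, some summand $S^3/\Gamma$ has $|\Gamma|=m(Z)$.

Cut $Z$ along spheres into punctured spherical space forms, one of them a punctured $S^3/\Gamma$. The universal cover $\tilde Z$ is then a tree of punctured $3$-spheres. Let $K_0$ be a piece with stabilizer $\Gamma$. Let $K_s$ be the union of the pieces within distance $s$ of $K_0$ in the tree. Put
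$$
\tilde N=\tilde Z\times\R,\qquad\Omega_s=K_s\times[-s,s].
$$
The group $\Gamma$ permutes the boundary spheres of $K_0$ freely, and the part of $K_s$ beyond each of them is a punctured ball. So $K_s$ embeds equivariantly in $S^3$. For each integer $T$, we can therefore embed $\Omega_T$ equivariantly in $S^3\times\R\subset S^4$. Extend $g|_{\Omega_T}$ to an invariant metric $g_T$ on $S^4$.

\emph{Step 2: an instanton with energy in $\Omega_1$.} Fix $\tilde\gamma\ne\pm1$, and a path $\sigma$ in $K_0\times\{0\}$ from a point to its image under $\tilde\gamma$. For $A\in\mathcal M(g_T)$, let $H(A)=\tilde\gamma^{-1}\circ P_\sigma$, where $P_\sigma$ is parallel transport.

As $c(A)\to\pm1$, the connection $A$ converges to a flat one on the complement of one pole. Hence $\tr H(A)$ tends to the trace of $\tilde\gamma$ at the other pole. These two limits differ by \eqref{traces}. Fix a number $\theta$ strictly between them which is not the trace of an element of $SU(2)$ of order dividing $2|\Gamma|$. By Proposition \ref{arc}, there is $A_T\in\mathcal M(g_T)$ with $\tr H(A_T)=\theta$.

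Now $H(A_T)^{2|\Gamma|}$ is the holonomy around a fixed loop made of translates of $\sigma$. Its distance from the identity is a positive constant. The loop bounds a disc in $K_0\times\{0\}$. By Fact \ref{Uh}(2),
\begin{equation}\label{eps}
\int_{\Omega_1}|F_{A_T}|^2\ge\epsilon_0>0,
\end{equation}
with $\epsilon_0$ independent of $T$.

\emph{Step 3: transfer to $\tilde N$.} The hypersurfaces $\partial\Omega_s$, $2\le s<T$, have disjoint neighbourhoods of a fixed width. On one of these the energy of $A_T$ is at most $8\pi^2/(T-2)$. Fix that $s$.

Divide $\partial\Omega_s$ into blocks $Q\times\{\pm s\}$ and $S_j\times[n,n+1]$, where $Q$ is a piece of $K_s$, $S_j$ is a component of $\partial K_s$, and $n$ is an integer. Their images in $\tilde N/\Gamma$ satisfy (a)--(c). Indeed, $g$ is invariant under $\pi_1(Z)\times\mathbf Z$, and only the two blocks $(K_0/\Gamma)\times\{\pm s\}$ fail to be simply connected. Apply Lemma \ref{flat} to the quotient $SO(3)$-connection. This gives an invariant connection $A'$ on $\Omega_s$ which is flat near $\partial\Omega_s$.

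Let $C_j$ be the part of $\tilde Z$ beyond $S_j$. The exterior of $\Omega_s$ is the union of the simply connected sets
$$
K_s\times[s,\infty),\qquad K_s\times(-\infty,-s],\qquad C_j\times\R .
$$
They meet in the same pattern as $K_s\times\{\pm s\}$ and $S_j\times[-s,s]$. By van Kampen's theorem, the inclusion of $\partial\Omega_s$ in the exterior is an isomorphism on $\pi_0$ and $\pi_1$. So the flat bundle near $\partial\Omega_s$ extends uniquely, and hence equivariantly, over the exterior.

We now have an invariant connection $A'$ on $\tilde N$ whose curvature has compact support. By \eqref{eps}, as $T\to\infty$,
\begin{equation}\label{Aprime}
\|F_{A'}\|_2^2\le8\pi^2+o(1),\qquad8\pi^2\kappa(A')\ge\epsilon_0-o(1).
\end{equation}

\emph{Step 4: the index.} The manifold $\tilde N$ is spin and complete, and its scalar curvature is uniformly positive. Hence $D_A^+$ is Fredholm whenever $F_A$ has compact support, and the untwisted operator has index zero \cite{GrL}.

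To compute the index of $D_{A'}^+$, we remove the holonomy at infinity. Put
$$
b=\sum_j\beta_j(z)\chi(t)\,\xi_j\,dt .
$$
Here $\chi\in C_c^\infty(-1,1)$ has integral $1$, and $\xi_j$ is a parallel section of $\mathfrak{su}(E)$ over $C_j\times\R$. The function $\beta_j$ on $C_j$ vanishes near $S_j$ and equals $1$ outside a thin collar of $S_j$.

The form $b$ is bounded, and every connection $A'+\tau b$ has compactly supported curvature. So the index is constant for $\tau\in[0,1]$. The added curvature is a multiple of $d\beta_j\wedge dt$, with support disjoint from that of $F_{A'}$. So the charge is constant too.

Beyond the collar, adding $b$ multiplies the parallel transport from $t=-\infty$ to $t=+\infty$ through $C_j\times\R$ by $\exp(-\xi_j)$. Choose the $\xi_j$ so that all these transports agree. Then $A'+b$ is trivial outside a compact set. The relative index theorem \cite[Section 4]{GrL} gives
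$$
\operatorname{ind}D_{A'}^+=\operatorname{ind}D_{A'+b}^+=-\kappa(A').
$$
For large $T$ this is negative, so $D_{A'}^-$ has non-zero $L^2$-kernel. Lemma \ref{cover}, Proposition \ref{basic} and \eqref{Aprime} now give
$$
Y(Z\times\R,[g])\le Y(\tilde N/\Gamma,[g])\le Y_0/\sqrt{|\Gamma|}+o(1).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem B]
The first inequality follows by translating test functions into the ends. For the second we may assume that $Z$ is connected and $\lambda_h>0$. Then $-8\Delta_h+R_h>0$, so $Z$ admits positive scalar curvature. If $\varphi>0$ is a first eigenfunction of $-6\Delta_h+R_h$, then $\varphi^2(h+dt^2)$ satisfies the hypothesis of Theorem \ref{per}.
\end{proof}

\section{Weighted projective planes}

Let $M=\CP^2_{(r,q,p)}$. Its orbifold fundamental group is trivial, and $b_1=b_2^-=0$. Its isotropy groups have order at most $p$.

\head{5.1. An instanton for every metric}
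In Sections 5.1 and 5.2 we assume that $p<q+r$. Put
$$
\kappa=\frac1p\Bigl(1-\frac{(q+r-p)^2}{4qr}\Bigr),\qquad\text{so that }0<\kappa<\frac1p .
$$

\begin{Fact}[\cite{Br,De}, {\cite[Section 3]{V}}]\label{SDE}
The orbifold $M$ has a K\"ahler metric $g_K$ with $W^-=0$ and positive scalar curvature. It is conformal to an Einstein metric $g_E$ with $R=12$, and $Y(M,[g_E])=I(g_E)=Y_0\sqrt\kappa$.
\end{Fact}

Let $P=\Lambda^-_{g_E}$, and let $A_0$ be its Levi-Civita connection. For any metric, the self-dual part of the curvature of $\Lambda^-$ is the trace-free Ricci tensor. So $A_0$ is an instanton. Since $W^-=0$, it has $|F_{A_0}|^2=3$, as on the unit sphere. Since $I(g_E)=12\Vol(M)^{1/2}$, its charge is $\kappa$.

For any metric $g$, the canonical isometry $(TM,g_E)\to(TM,g)$ identifies $P$ with $\Lambda_g^-$. A connection $A$ on $P$ then makes $S\otimes S^-$ a twisted spinor bundle. We have $S^-\otimes S^-=\Lambda^0\oplus\Lambda^-$ and $S^+\otimes S^-=\Lambda^1$. By Hodge theory and the homotopy invariance of the index,
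\begin{equation}\label{index}
\dim\ker D_A^--\dim\ker D_A^+=1+b_2^--b_1=1 .
\end{equation}

\begin{Lemma}\label{conc}
If a $1$-form $\alpha$ satisfies $\nabla\alpha=\lambda g_E$ for some function $\lambda$, then $\alpha=0$.
\end{Lemma}

\begin{proof}
We have $R(U,V)\alpha^\sharp=d\lambda(U)V-d\lambda(V)U$. Taking the trace gives $d\lambda=-\alpha$. Hence the Weyl tensor annihilates $\alpha^\sharp$. In dimension four, $W_{ijkl}W_{mjkl}=\frac14|W|^2g_{im}$, so $|W||\alpha|=0$. But $W^+$ is nowhere zero, because $g_K$ is K\"ahler with positive scalar curvature.
\end{proof}

\begin{Proposition}\label{exist}
For every orbifold metric $g$ on $M$, the bundle $P$ carries a $g$-instanton.
\end{Proposition}

\begin{proof}
We divide by the full $SO(3)$ gauge group of $P$, and apply Fact \ref{deg} along a path of metrics from $g_E$ to $g$.

\emph{Compactness and irreducibility.} Since $\kappa<1/p$, Fact \ref{Uh}(1) excludes concentration. The holonomy group of an instanton on $P$ is connected. If it were abelian, the curvature would be a non-zero anti-self-dual harmonic form, contrary to $b_2^-=0$. So the holonomy is $SO(3)$, and the stabilizer is trivial. It remains to show that, for $g_E$, the moduli space is a single transverse point.

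\emph{Uniqueness.} Let $A$ be a $g_E$-instanton on $P$. By \eqref{index} and Fact \ref{SDE}, Lemma \ref{equal} applies. So $A$ is isomorphic to the Levi-Civita connection on $\Lambda^-$ of a metric $\varphi^{-2}g_E$. This metric is Einstein, because $F_A^+=0$. Hence $\nabla d\varphi$ is a multiple of $g_E$, and $\varphi$ is constant by Lemma \ref{conc}. Thus $A$ is gauge equivalent to $A_0$.

\emph{Vanishing of $H^2_{A_0}$.} This space consists of the closed $P$-valued self-dual $2$-forms $\omega$, so we may compute with $g_K$. Since $F_{A_0}^+=0$,
$$
\nabla^*\nabla\omega+(R/3-2W^+)\omega=0 .
$$
For a K\"ahler metric, $R/3-2W^+$ has eigenvalues $0,R/2,R/2$, and its kernel is spanned by the K\"ahler form. So $\omega$ is the K\"ahler form times a parallel section of $P$. Hence $\omega=0$.

\emph{Vanishing of $H^1_{A_0}$.} Here we use $g_E$. The operator $(d_{A_0}^*,\sqrt2\,d_{A_0}^+)$ is the Dirac operator twisted by $S^+\otimes\mathrm{Sym}^2S^-$. It acts on
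$$
\Lambda^1\otimes P_{\mathbf C}=(S^+\otimes S^-)\oplus(S^+\otimes\mathrm{Sym}^3S^-),
$$
and this splitting is parallel. The factor $S^+$ contributes nothing to $F^-$, because $g_E$ is Einstein.

Since $W^-=0$, the term $F^-\cdot$ on $S^-\otimes\mathrm{Sym}^kS^-$ is the same as on the unit sphere. By the Casimir formula, it equals $-(k+2)$ on $\mathrm{Sym}^{k-1}S^-$ and $k$ on $\mathrm{Sym}^{k+1}S^-$. So \eqref{Lich} becomes $\nabla^*\nabla-1$ on the first summand and $\nabla^*\nabla+5$ on the second.

An element of the kernel is therefore a $1$-form $\alpha$ with $\nabla^*\nabla\alpha=\alpha$. Bochner's formula gives $\|d\alpha\|^2+\|d^*\alpha\|^2=4\|\nabla\alpha\|^2$. On the other hand,
$$
|\nabla\alpha|^2=|(\nabla\alpha)_0|^2+\tfrac12|d\alpha|^2+\tfrac14|d^*\alpha|^2,
$$
where $(\nabla\alpha)_0$ is the trace-free symmetric part. Thus $(\nabla\alpha)_0=0$ and $d\alpha=0$. By Lemma \ref{conc}, $\alpha=0$.

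The section $A\mapsto F_A^+$ therefore has index zero and odd degree.
\end{proof}

Propositions \ref{exist} and \ref{basic}, together with \eqref{index}, give $Y(M,[g])\le Y_0\sqrt\kappa$ for every $g$. Equality holds for $g_E$. This proves the formula of Theorem C for $p<q+r$.

\head{5.2. Arbitrary slice metrics}

\begin{Proposition}\label{allh}
Every cylindrical metric $\bar g$ on the regular part $X$ of $M$ satisfies $Y(X,[\bar g])\le Y_0\sqrt\kappa$.
\end{Proposition}

\begin{proof}
We may assume $\lambda_h>0$. Let $X(T)=\{t\le T\}$. Close up $(X(T),\bar g)$ with orbifold caps $B^4/\Gamma_j$, whose metrics do not depend on $T$. This gives a metric on $M$, and Proposition \ref{exist} gives an instanton $A_T$ on $P$.

For some $s<T-3$, the energy of $A_T$ near $Z\times\{s\}$ is $O(1/T)$. Flatten it there by Lemma \ref{flat}. The part of $M$ beyond $t=s$ is uniformized by balls. On each ball the modified connection is flat near the boundary sphere, so its charge is an integer. This integer lies between $-o(1)$ and $p\kappa+o(1)<1$, so it is zero. Hence the energy of $A_T$ beyond $t=s$ tends to $0$.

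By Fact \ref{Uh}(1), the original connection $A_T$ is therefore $C^0$-close to a flat connection on the fixed region $M\setminus X(T-1)$. Cut off the difference between $t=T-1$ and $t=T$. We obtain a connection $A'$ on $P$ which is flat outside $X(T)$ and has energy at most $8\pi^2\kappa+o(1)$.

We claim that \eqref{index} holds for the $L^2$-kernels of $D_{A'}$ on $(X,\bar g)$. Each component of $(Z,h)$ is conformal to a metric of positive scalar curvature. On a spherical space form, the space of such metrics is connected \cite{BK}. So $h$ can be joined to the round metric through metrics with positive Yamabe constant. Along this path, the Dirac operator on $Z$ twisted by a flat unitary bundle is invertible. The $L^2$-index is therefore constant \cite{APS}.

For round slices, a cylindrical metric is conformal to an orbifold metric. Multiplication by $e^{3t/2}$ on the ends identifies its $L^2$-harmonic spinors with the smooth harmonic spinors of the orbifold. This proves the claim. Now apply Theorem A and let $T\to\infty$.
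\end{proof}

\head{5.3. The case $p\ge q+r$}
The upper bounds in Theorem C now follow from Theorem B. For the lower bound we smooth an Einstein metric with a cone angle.

The moment triangle of $M$ is
$$
\Delta=\{\ell_0,\ell_1,\ell_2\ge0:\ r\ell_0+q\ell_1+p\ell_2=1\},
$$
and its lattice area is $|\Delta|=1/(2rqp)$. We recall the description of toric metrics in \cite{Ab}. A positive definite Hessian $G$ on the interior of $\Delta$ defines the K\"ahler metric
$$
G_{ij}\,dx^idx^j+G^{ij}d\theta_id\theta_j,\qquad\text{with }R=-\partial_i\partial_jG^{ij}.
$$
Its volume form does not depend on $G$. It extends to an orbifold metric on $M$ if $G-\frac12\sum d\ell_i^2/\ell_i$ is smooth on $\Delta$ and $\ell_0\ell_1\ell_2\det G$ is smooth and positive on $\Delta$.

Fix $\beta$ with $q<\beta p<q+r$, so that $\beta<1$. Put $L_0=\ell_0$, $L_1=\ell_1$, $L_2=\ell_2/\beta$ and $L=L_0+L_1+L_2$. Let $g_\beta$ be the metric defined by
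$$
G_\beta=\frac12\Bigl(\sum_i\frac{dL_i^2}{L_i}-\frac{dL^2}{L}\Bigr).
$$
Locally this is Bryant's self-dual K\"ahler metric with the real weights $(w_0,w_1,w_2)=(r,q,\beta p)$; see \cite{Br,Ab}. On $M$ it has cone angle $2\pi\beta$ along $\{\ell_2=0\}$, and near this curve it arises from a smooth orbifold metric by rescaling an angle.

The scalar curvature $f$ of $g_\beta$ is affine on $\Delta$. Its values $f_i$ at the vertices are positive multiples of $w_0+w_1+w_2-2w_i$ \cite[Section 3]{V}. So $f>0$, and $f^{-2}g_\beta$ is Einstein \cite{De}.

\begin{Fact}[Mondello \cite{Mo}]\label{Mond}
Let $g$ be an iterated edge metric on a compact stratified space, with cone angles less than $2\pi$ along the strata of codimension two. If $g$ is Einstein with positive constant on the regular set, then its Yamabe constant equals $I(g)$.
\end{Fact}

\begin{Lemma}\label{edge}
$Y(M,[g_\beta])\ge\dfrac{\beta p}{q+r}\cdot\dfrac{Y_0}{\sqrt p}$.
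\end{Lemma}

\begin{proof}
Integration by parts gives (cf.\ \cite{Do})
$$
\int_\Delta R\varphi=2\int_{\partial\Delta}\varphi\,d\sigma-\int_\Delta G_\beta^{ij}\varphi_{ij},
$$
where $d\sigma\wedge dL_i=\pm dx$ on the side $\{L_i=0\}$. This side has measure $2|\Delta|w_i$. For $\varphi=f^{-2}$ we have $G_\beta^{ij}\varphi_{ij}=6|d(f^{-1})|^2$. Hence
$$
\cE_{g_\beta}(f^{-1})=8\pi^2\int_{\partial\Delta}f^{-2}d\sigma=16\pi^2|\Delta|\,\frac{\sum w_if_i}{f_0f_1f_2}.
$$
Put $e=f_0f_1+f_1f_2+f_0f_2$. Then $\int_Mf^{-4}=4\pi^2|\Delta|\,e/(3f_0^2f_1^2f_2^2)$. By Fact \ref{Mond},
$$
Y(M,[g_\beta])=I(f^{-2}g_\beta)=4\pi\sqrt{\frac6{rqp}}\;\frac{\sum w_if_i}{\sqrt e}.
$$
Finally, since $(f_0+f_2)(f_1+f_2)\ge e$,
$$
\frac{q+r}{\beta p}\sum w_if_i\ge r(f_0+f_2)+q(f_1+f_2)\ge2\sqrt{qre}.\qedhere
$$
\end{proof}

\begin{Lemma}\label{smooth}
$Y^{\orb}(M)\ge\min\{Y(M,[g_\beta]),\,Y_0/\sqrt p\}$.
\end{Lemma}

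\begin{proof}
Write $x=\ell_2$, and put
$$
\phi_\epsilon(x)=\beta x+(1-\beta)\frac{\epsilon x}{\epsilon+x},\qquad
G_\epsilon=G_\beta+\frac12\Bigl(\frac1{\phi_\epsilon}-\frac1{\beta x}\Bigr)dx^2 .
$$
Then $\beta\le\phi_\epsilon'\le1$, $\phi_\epsilon'(0)=1$ and $\phi_\epsilon''\le0$. Away from $\{x=0\}$, the corresponding metrics $g_\epsilon$ converge smoothly to $g_\beta$.

\emph{Step 1: the metrics near $\{x=0\}$.} Near a point of this side, use the coordinates $(x,y)$, where $y$ is $\ell_0$ or $\ell_1$, chosen so that the other one is positive. Then
$$
G_\epsilon=D^{-1}+B,\qquad D=\operatorname{diag}(2\phi_\epsilon,2y),
$$
with $B$ smooth and independent of $\epsilon$. Therefore, uniformly in $\epsilon$,
\begin{equation}\label{diag}
D^{1/2}G_\epsilon D^{1/2}=\operatorname{diag}\bigl(1,\,1+2yB_{22}(0,y)\bigr)+O(\sqrt x).
\end{equation}
The second entry is positive, because on this side $G_\beta$ restricts to $(L_1dL_0-L_0dL_1)^2/(2L_0L_1L)$. So for small $\epsilon$ the $g_\epsilon$ are orbifold metrics. They and $g_\beta$ are uniformly equivalent to a fixed orbifold metric.

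Moreover, $G_\epsilon^{-1}=(1+DB)^{-1}D=\mathcal H(x,y,\phi_\epsilon(x))$. Here $\mathcal H(x,y,\phi)$ is smooth, does not depend on $\epsilon$, and satisfies $\mathcal H^{11}=2\phi+O(\phi^2)$. Thus
$$
R_{g_\epsilon}=-\phi_\epsilon''\,\partial_\phi\mathcal H^{11}+O(1)\ge-C .
$$
By dominated convergence, the negative part of $R_{g_\epsilon}-f$ tends to $0$ in $L^2$.

\emph{Step 2: a uniform Sobolev inequality.} At a point of $\{x=0\}$, take uniformizing coordinates $z=\sqrt{2x}\,e^{i\theta_1}$ and $w=\sqrt{2y}\,e^{i\theta_2}$. The isotropy there has order at most $q$. By \eqref{diag} and $\beta x\le\phi_\epsilon\le x$,
$$
|dv|_{g_\epsilon}^2\ge(1-O(\sqrt x))\bigl(\beta|d_zv|^2+|d_wv|_k^2\bigr),
$$
where $k$ is a fixed smooth metric in $w$ with Euclidean area form. After rescaling $z$, we see that the local Sobolev constant at this point is at least $Y_0\sqrt{\beta/q}>Y_0/\sqrt p$, uniformly in $\epsilon$. At all other points it is at least $Y_0/\sqrt p$.

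A partition of unity now gives, for each $\delta>0$, a constant $C_\delta$ such that
\begin{equation}\label{sob}
(Y_0/\sqrt p-\delta)\|v\|_4^2\le6\int|dv|_{g_\epsilon}^2+C_\delta\|v\|_2^2
\end{equation}
for all $v$ and all small $\epsilon$.

\emph{Step 3: passing to the limit.} Choose $u_\epsilon$ with $\|u_\epsilon\|_4=1$ and $\cE_{g_\epsilon}(u_\epsilon)\le Y(M,[g_\epsilon])+\epsilon$. These functions are bounded in $W^{1,2}$. Along a subsequence, $u_\epsilon=u+v_\epsilon$, where $v_\epsilon\to0$ weakly in $W^{1,2}$, strongly in $L^2$, and almost everywhere.

By the Brezis--Lieb lemma, $\|v_\epsilon\|_4^4\to1-\tau$, where $\tau=\|u\|_4^4$. The inverse metrics converge boundedly almost everywhere. So Step 1 and \eqref{sob} give
\begin{align*}
\liminf\cE_{g_\epsilon}(u_\epsilon)&\ge\cE_{g_\beta}(u)+\liminf\,6\int|dv_\epsilon|_{g_\epsilon}^2\\
&\ge Y(M,[g_\beta])\sqrt\tau+\frac{Y_0}{\sqrt p}\sqrt{1-\tau}.
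\end{align*}
Since $\sqrt\tau+\sqrt{1-\tau}\ge1$, the lemma follows.
\end{proof}

Letting $\beta p\to q+r$ in Lemmas \ref{edge} and \ref{smooth} gives $Y^{\orb}(M)\ge Y_0/\sqrt p$. In both ranges of weights, equality for round slices is \cite[Theorems A and B]{AB}. This completes the proof of Theorem C.

\section{Closed examples}

\head{6.1. The surgery constant}
Let $H_c^2$ be the complete simply connected surface of curvature $-c^2$, and put $\mu_c=Y(H_c^2\times S^2,[g_{\rm prod}])$.

\begin{Fact}[Ammann--Dahl--Humbert \cite{ADH1,ADH2}]\label{surg}
If the closed $4$-manifold $N'$ is obtained from $N$ by a surgery of dimension $0$ or $1$, then $Y(N')\ge\min\{Y(N),\inf_{0\le c\le1}\mu_c\}$. Moreover, $\mu_c\ge cY_0$.
\end{Fact}

The bound $\inf\mu_c\ge0.63\,Y_0$ of \cite{ADH2} suffices for Theorem D when $m(Z)\ge3$. The case $m(Z)=2$ needs the following improvement.

\begin{Proposition}\label{five}
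For $0\le c\le1$ we have $\mu_c\ge\frac57Y_0>Y_0/\sqrt2$.
\end{Proposition}

\begin{proof}
We may assume $c\le5/7$. As in \cite{ADH2}, it suffices to consider compactly supported Lipschitz functions $u\ge0$ which are radial and non-increasing in the factor $H_c^2$.

A disc of area $\alpha$ in $H_c^2$ has squared perimeter $4\pi\alpha+c^2\alpha^2$. Transplant $u$ to $\R^2\times S^2$, preserving areas, and use Hardy's inequality $\int\alpha^2u_\alpha^2\,d\alpha\ge\frac14\int u^2d\alpha$. The scalar curvature is $2-2c^2$, and $\frac13-\frac{c^2}{12}\ge\frac27$. Hence
\begin{equation}\label{red}
\tfrac16\cE(u)\ge\int_{\R^2\times S^2}\bigl(|du|^2+\tfrac27u^2\bigr).
\end{equation}

\emph{Step 1: the sphere.} We claim that every non-zero $v\ge0$ on $S^2$ satisfies
\begin{equation}\label{fib}
\int_{S^2}\bigl(|dv|^2+\tfrac27v^2\bigr)\ge\frac{25}{49}\cdot\frac{3\pi}2\left(\frac{\int v^4}{\int v^3}\right)^2 .
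\end{equation}
We use the sharp inequality of Del Pino and Dolbeault \cite{DD} on $\R^2$:
$$
\int|dw|^2\ge\frac{3\pi}2\left(\frac{\int w^4}{\int w^3}\right)^2\qquad(w\ge0),
$$
with equality for $w=(1+|x|^2)^{-1}$.

By symmetrization, $v$ is a non-decreasing function of the normalized area $s\in[0,1]$, and $\int|dv|^2=4\pi\int s(1-s)v'^2ds$. Put $k(s)=\frac75s^{2/7}$ and $\alpha(s)=\int_s^1k^{-4}$. Let $w=k(s)v(s)$ on the planar circle which encloses area $4\pi\alpha(s)$. Then $\int w^4=\int v^4$. Since $1/k$ is decreasing with mean $1$, Chebyshev's inequality gives $\int w^3\le\int v^3$.

With $y=s^{1/7}$ we have $\alpha k^4=7s(1-y)$. Integrating by parts,
\begin{align*}
\frac1{4\pi}\int|dw|^2&=\int_0^1\alpha k^4\,((kv)')^2\,ds\\
&=\frac{49}{25}\int_0^1\Bigl[7sy^4(1-y)\,v'^2+\tfrac27(3y^{-2}-2y^{-3})\,v^2\Bigr]ds .
\end{align*}
Since $7y^4(1-y)\le1-y^7$ and $3y^{-2}-2y^{-3}\le1$, we obtain \eqref{fib}.

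\emph{Step 2: the plane.} For $x\in\R^2$ put $a(x)=\int_{S^2}u^4$ and $b(x)=\int_{S^2}u^3$. Then $|db|^2\le9a\int_{S^2}|d_xu|^2$. By \eqref{red}, \eqref{fib} and a dilation of $\R^2$, it remains to prove that
\begin{equation}\label{base}
\int_{\{a>0\}}\Bigl(\frac{|db|^2}{9a}+\frac{3\pi}2\frac{a^2}{b^2}\Bigr)\ge\frac{Y_0}6\Bigl(\int a\Bigr)^{1/2}.
\end{equation}
We use the transport method of \cite{CNV}. Let $a_0=\frac\pi3(1+|x|^2)^{-3}$, and normalize $u$ so that $\int a=\int a_0=\pi^2/6$. Let $T$ be the monotone radial map which carries $a\,dx$ to $a_0\,dx$. Then
$$
\operatorname{div}T\ge2\sqrt{a/a_0(T)},\qquad\frac{|db|^2}{9a}\ge-\tfrac43\,db(T)-4a|T|^2 .
$$
Since $b$ is radial and non-increasing, Tonelli's theorem gives $-\int db(T)=\int b\operatorname{div}T$. By the arithmetic--geometric mean inequality,
$$
\tfrac83\,b\sqrt{a/a_0(T)}+\frac{3\pi}2\frac{a^2}{b^2}\ge6a(1+|T|^2).
$$
So the left side of \eqref{base} is at least $\int a_0(6+2|x|^2)=4\pi^2/3$. This equals the right side.
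\end{proof}

\head{6.2. Proof of Theorem D}
If a conformal class on $S^1\times Z$ has positive Yamabe constant, it contains a metric of positive scalar curvature. Lemma \ref{cover} and Theorem \ref{per} then give $Y(S^1\times Z)\le Y_0/\sqrt{m(Z)}$.

For the lower bound, first let $Z=S^3/\Gamma$ be round. Lifting test functions to $S^3\times\R$ shows that $Z\times\R$ has Yamabe constant at least $Y_0/\sqrt{|\Gamma|}$. On a circle of length $l$, choose $\eta_1,\eta_2$ supported in intervals, with $\eta_1^2+\eta_2^2=1$ and $|d\eta_i|\le C/l$. For the product metric on $S^1\times Z$,
$$
(1+C'l^{-2})\,\cE(u)\ge\sum_i\cE(\eta_iu)\ge\frac{Y_0}{\sqrt{|\Gamma|}}\sum_i\|\eta_iu\|_4^2\ge\frac{Y_0}{\sqrt{|\Gamma|}}\|u\|_4^2 .
$$
Letting $l\to\infty$ gives $Y(S^1\times Z)\ge Y_0/\sqrt{|\Gamma|}$.

In general, $Z$ is obtained by $0$-dimensional surgeries from a disjoint union of space forms $S^3/\Gamma_i$, with $\max|\Gamma_i|=m(Z)\ge2$. The product of such a surgery with $S^1$ is a $0$-dimensional surgery followed by a $1$-dimensional one. By Fact \ref{surg} and Proposition \ref{five},
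$$
Y(S^1\times Z)\ge\min\bigl\{Y_0/\sqrt{m(Z)},\ \tfrac57Y_0\bigr\}=Y_0/\sqrt{m(Z)}.
$$
This proves Theorem D.\hfill$\Box$

\end{document}
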